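\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\fin}{\hfill$\square$\medskip}

\title{Finite lifespan beyond the Strauss-type exponent for the semilinear wave equation in the Einstein-de~Sitter spacetime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study small solutions of the wave equation with the self-interaction $|\psi|^p$ in the Einstein-de~Sitter spacetime with $n$ spatial dimensions. Their lifespan is known to be finite up to an exponent $p_{cr}(n)=1+O(1/n)$, which was expected to be critical. For $n\ge12$ we extend this range to
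$p<\frac14\big(n-1+\sqrt{n^2-10n-7}\,\big)\sim n/2$, even integers excepted, and we prove that the new upper bound is sharp. The data are smooth, arbitrarily small, and supported in a fixed ball. The same argument shows that in the Minkowski spacetime with $n\ge11$ small data global existence fails for an interval of powers above the Strauss exponent, again with the even integers excepted.

\medskip
\noindent{\it Keywords:} Einstein-de~Sitter spacetime; Finite lifespan; Strauss exponent; Focusing of singularities

\medskip
\noindent Mathematics Subject Classification 2020: 35L71; 35B44; 35B33; 35Q05; 35Q75
\end{abstract}

\section{Introduction}

A massless scalar field with a power self-interaction obeys a semilinear covariant wave equation. In the Einstein-de~Sitter universe the scale factor is $t^{2/3}$, so the coefficients of this equation are singular at $t=0$. Following \cite{GKY,GY}, we consider the weighted initial value problem
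\begin{equation}\label{S}
\begin{cases}
\psi_{tt}-t^{-4/3}A(x,D_x)\psi+2t^{-1}\psi_t=|\psi|^p,\qquad t>0,\ x\in\R^n,\\[2pt]
\displaystyle\lim_{t\to0^+}t\psi=\varphi_0,\qquad
\lim_{t\to0^+}\big(t\psi_t+\psi+3t^{-1/3}A(x,D_x)\varphi_0\big)=\varphi_1 .
\end{cases}
\end{equation}
Here $A(x,D_x)u=a(x)^{-1}\sum_{k,j}\partial_k(a_{kj}(x)\partial_ju)$ is elliptic, the coefficients are smooth, $a>0$, $a_{kj}=a_{jk}$, and $A=c\Delta$ with some $c>0$ outside a compact set. We call a ball {\it flat} if $A=c\Delta$ on it.

Let $p_0(n)$ be the positive root of $(n+3)p^2-(n+13)p-2=0$, and put
\[
p_{cr}(n)=\max\{p_0(n),\,1+6/n\}.
\]
Galstian and Yagdjian \cite[Theorem~1.1]{GY} proved that for $1<p<p_{cr}(n)$ there are data in $C_0^\infty$, arbitrarily small in any given Sobolev norm, for which (\ref{S}) has no global solution. For $A=\Delta$ and data at $t=1$, Palmieri \cite{P} and Tsutaya and Wakasugi \cite{TW1,TW2} reached the endpoint $p=p_{cr}(n)$ and estimated the lifespan. Global existence above the Strauss-type exponent is listed as an open problem by Ebert and Marques \cite{EM}, who obtained global solutions for large damping. To our knowledge, no blow-up of small data with a fixed support has been found for $p>p_{cr}(n)$.

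We show that in high dimensions the blow-up range is much larger. For $n\ge11$ define
\[
p_\pm(n)=\frac{n-1\pm\sqrt{n^2-10n-7}}4 .
\]
For $p>1$ the inequality $p_-(n)<p<p_+(n)$ is equivalent to
\begin{equation}\label{cond}
\frac{n-1}2-\frac2{p-1}>p+1 .
\end{equation}
We have $p_-(11)=2$, $p_+(11)=3$, and $p_-(n)<p_{cr}(n)$ for all $n\ge12$. As $n\to\infty$,
\[
p_{cr}(n)=1+\frac{12}n+O(n^{-2}),\qquad p_+(n)=\frac{n-3}2+O(n^{-1}).
\]

We take $\varphi_0=0$, so that the solution does not inherit the singularity $t^{-1}\varphi_0$. Let $t_0$ denote the initial time. We call $\psi$ a {\it strong solution} on $[t_0,T)$ if
\[
\psi\in L^\infty_{loc}([t_0,T);H^1_{loc}),\qquad |\psi|^{p-1}\in L^1_{loc}([t_0,T);L^n_{loc}),
\]
and the equation and the initial conditions hold in the sense of distributions. In this class the energy method gives uniqueness. The class contains all locally bounded solutions with smooth data. A {\it radial continuation} of $\psi$ to $(t_0,T)\times B$ is a function in $L^p_{loc}((t_0,T)\times B)$ that is radial about the center of the ball $B$, solves the equation in the sense of distributions, and equals $\psi$ for $t$ close to $t_0$. No differentiability is required of it.

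\begin{theorem}\label{T1}
Let $n\ge11$, let $p_-(n)<p<p_+(n)$, and assume that $p$ is not an even integer. For every flat ball $B$ and all $T>0$, $\varepsilon>0$, $s\in\R$ there is a function $\varphi_1\in C_0^\infty(B)$, radial about the center of $B$, with $\|\varphi_1\|_{H^s(\R^n)}<\varepsilon$, such that the problem (\ref{S}) with $\varphi_0=0$ has the following properties.
\begin{itemize}
\item[(i)] On some interval $[0,T_0)$ it has a strong solution, which is supported in $B$ and is of class $C^2$ for $t>0$.
\item[(ii)] It has no strong solution on $[0,T)$. This remains true if $\varphi_1$ is changed outside $B$.
\item[(iii)] The solution in (i) has no radial continuation to $(0,T)\times B$.
\end{itemize}
\end{theorem}

Thus for $n\ge12$ this theorem and that of \cite{GY} together cover every $p\in(1,p_+(n))$ other than an even integer. Since $B$ and $T$ are arbitrary, even local solvability can fail.

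\begin{corollary}\label{C1}
For $n$, $p$, $B$ as in Theorem~\ref{T1} there is $\varphi\in C_0^\infty(B)$ such that, for every positive integer $j$, the problem (\ref{S}) with $\varphi_0=0$, $\varphi_1=\varphi/j$ has no strong solution on any interval $[0,T)$.
\end{corollary}

The singularity at $t=0$ is not responsible for this effect. Consider, with arbitrary real $k$ and $\mu$, the problem
\begin{equation}\label{R}
\begin{cases}
\psi_{tt}-t^{-2k}A(x,D_x)\psi+\mu t^{-1}\psi_t=|\psi|^p,\qquad t>1,\ x\in\R^n,\\
\psi(x,1)=\varphi_0(x),\qquad\psi_t(x,1)=\varphi_1(x).
\end{cases}
\end{equation}
The case $\mu=2$, $0<k<1$ is the subject of \cite[Theorem~1.3]{GY} and \cite{P}.

\begin{theorem}\label{T2}
Let $n$, $p$, $B$, $\varepsilon$, $s$ be as in Theorem~\ref{T1}, and let $T>1$. There are radial $\varphi_0,\varphi_1\in C_0^\infty(B)$ with $\|\varphi_0\|_{H^s}+\|\varphi_1\|_{H^s}<\varepsilon$ for which (i)--(iii) hold for the problem (\ref{R}), with the initial time $1$ in place of $0$. The analog of Corollary~\ref{C1} holds as well.
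\end{theorem}

The next theorem shows that the bound $p_+(n)$ cannot be raised and that even powers are true exceptions.

\begin{theorem}\label{T3}
Let $A=\Delta$ and $n\ge12$. Assume that either $p>p_+(n)$ or $p\in\{4,6,8,\dots\}$. Then there are $s$ and $\varepsilon>0$ such that the problem (\ref{S}) has a strong solution on $[0,\infty)$ whenever $\varphi_0=0$ and $\|\varphi_1\|_{H^s}+\|\varphi_1\|_{L^{2n/(n+2)}}<\varepsilon$.
\end{theorem}

For $A=\Delta$ and $n\ge12$ we leave undecided only $p=2$ and $p=p_+(n)$. We make no claim about non-radial weak solutions that are not strong, nor about the behavior of $\int a\psi\,dx$, which is the quantity followed in \cite{GY}.

With a fixed support we obtain nothing new for $n\le10$. The statement in \cite{GY}, however, does not restrict the support. In that formulation an elementary argument enlarges the range in every dimension $n\ge3$, since $1+12/n>p_{cr}(n)$. The exponent $1+12/n$ is the analog of the Fujita exponent for $L^2$ data (cf.\ \cite{IO}).

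\begin{proposition}\label{P1}
Let $n\ge3$ and $1<p<1+12/n$. For all $\varepsilon>0$ and $s$ there are a flat ball $B$, a time $T$, and $\varphi_1\in C_0^\infty(B)$ with $\|\varphi_1\|_{H^s}<\varepsilon$ for which (i)--(iii) of Theorem~\ref{T1} hold.
\end{proposition}

\noindent{\bf Example 1.} For $n=12$ the upper end of the blow-up range moves from $p_{cr}\approx1.74$ to $p_+\approx3.78$. For $n=100$ it moves from about $1.11$ to about $48.46$.

\smallskip
\noindent{\bf Example 2.} Let $A=\Delta$ and $n\ge13$, so that $p_+(n)\ge3+\sqrt2$. Small solutions of (\ref{S}) are global for $p=4$, but need not be global for powers arbitrarily close to $4$ on either side. Hence no single exponent separates blow-up from global existence.

\smallskip
\noindent{\bf Example 3.} For $k=\mu=0$ and $A=\Delta$, (\ref{R}) is the wave equation in the Minkowski spacetime. The Strauss conjecture predicts global small solutions for all $p$ above the Strauss exponent. This is known for $p\le(n+3)/(n-1)$ \cite{GLS}, and without an upper bound on $p$ for $n\le9$ \cite{SW}. By Theorem~\ref{T2}, the conjecture without an upper bound on $p$ is false for every $n\ge11$, both for strong solutions and for radial continuations. The case $k=0$, $\mu>0$ gives the same answer to the question on the Euler-Poisson-Darboux equation formulated in \cite{LY}.

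\medskip
The mechanism differs from that of \cite{GY,P,TW1,TW2}. If $\psi$ has a simple zero along a piece of an incoming light cone, then the term $|\psi|^p$ creates a singularity of order $p+1$ on that cone. Near the vertex this singularity has size $r^{p+1-(n-1)/2}$. On the other hand, the sign of $|\psi|^p$ forces every solution to be $O(r^{-2/(p-1)})$ in the mean. The two facts are incompatible under the condition (\ref{cond}).

The loss of smoothness at simple zeros was used for heat and Schr\"odinger equations by Cazenave, Dickstein and Weissler \cite{CDW} and by Pineau and Taylor \cite{PT}. The latter paper is the closest to ours. It shows that in high dimensions there may be no solution in any Sobolev space at or above the scaling regularity, and it notes that its methods extend to wave equations. Here we also exclude radial solutions that are merely in $L^p_{loc}$. Our mean bound comes from the test function method \cite{MP}. For the transport of singularities in one space variable see \cite{RR}, and for nonlinear effects of focusing see \cite{JMR}.

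Section~\ref{S2} contains the proofs of Theorem~\ref{T1}, Corollary~\ref{C1} and Proposition~\ref{P1}. Theorem~\ref{T2} is proved in Section~\ref{S3} and Theorem~\ref{T3} in Section~\ref{S4}. The local existence and uniqueness statements used along the way are collected in Section~\ref{S5}, which is independent of the other proofs.

\section{Proof of Theorem~\ref{T1}}\label{S2}

We first check that $p_-(n)<p_0(n)$ for $n\ge12$. The number $x=p_-(n)-1$ satisfies $n=5+2x+4/x$ and $0<x<3/4$. At $p=1+x$ the polynomial defining $p_0(n)$ therefore equals $2x^3+10x^2+2x-8$, which is negative.

We treat (\ref{S}) and (\ref{R}) together as long as possible; for (\ref{S}) we set $k=2/3$, $\mu=2$. After a translation and a dilation, $B=B_R(0)$ and $A=\Delta$ on $B$. In the variable $\tau=\int_{t_0}^t t_1^{-k}dt_1$ the equation in $B$ reads
\begin{equation}\label{conf}
\psi_{\tau\tau}+b(\tau)\psi_\tau-\Delta\psi=\rho(\tau)|\psi|^p,\qquad b=(\mu-k)t^{k-1},\quad\rho=t^{2k}.
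\end{equation}
For (\ref{S}) we have $b=4/\tau$, $\rho=(\tau/3)^4$, and $\psi|_{\tau=0}=\varphi_1$. For (\ref{R}) the functions $b$, $\rho$ are smooth near $\tau=0$.

For radial $\psi$ put
\[
r=|x|,\qquad\xi=\tau+r,\qquad\eta=\tau-r,\qquad W=e^{\frac12\int b}\,r^{(n-1)/2}\psi .
\]
In $r>0$ the equation becomes
\begin{equation}\label{W}
4W_{\xi\eta}=H:=VW+\beta|W|^p,
\end{equation}
where
\[
V=\frac{b'}2+\frac{b^2}4-\frac{(n-1)(n-3)}{4r^2},\qquad
\beta=\rho\,e^{-\frac{p-1}2\int b}\,r^{-\kappa},\qquad\kappa=\frac{(n-1)(p-1)}2 .
\]
By a {\it triangle} we mean a set $\{\tau\ge0,\ \xi\le\xi',\ \eta\le\eta'\}$ contained in $r>0$.

Fix $\tau_*>0$ and let $z=\xi-\tau_*$, $y=\tau_*-\eta$. Then $r=(y+z)/2$ and $\tau=\tau_*-(y-z)/2$. The ray $z=0$, $y>0$ is the backward light cone with the vertex $\tau=\tau_*$, $x=0$. The first lemma says that a solution which exists up to the vertex has almost no simple zeros on this cone.

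\begin{lemma}\label{L1}
Assume (\ref{cond}), and let $p>1$ not be an even integer. Let $0<\delta\le1/4$, and suppose that $b$, $\rho$ are smooth and $\rho>0$ on the closure of
\[
\Sigma=\{0<y\le y_0,\ |z|\le2\delta y\}.
\]
Let $W\in L^p_{loc}$ solve (\ref{W}) in the sense of distributions in a neighborhood of $\Sigma$, and let $W$ be smooth near the side $y=y_0$. Then for almost every $y\in(0,y_0)$ the function $W(\cdot,y)$ is $C^1$ near $z=0$, and
\[
W(0,y)=0\quad\Longrightarrow\quad W_z(0,y)=0 .
\]
\end{lemma}

\pf Put
\[
\sigma=\frac{n-1}2-\frac2{p-1},\qquad\theta=\sigma-p-1>0,
\]
so that $p\sigma-\kappa=\sigma-2$. Let $I=[-\delta,\delta]$ and
\[
U^y(X)=y^{-\sigma}W(yX,y)\quad(X\in I),\qquad m(y)=\|U^y\|_{L^p(I)} .
\]

{\it Step 1. The mean bound.} For $L\le y_0/4$ the function $U(X,Y)=L^{-\sigma}W(LX,LY)$ satisfies
\[
-4U_{XY}=V_LU+\beta_L|U|^p\qquad\text{in }\{1/2<Y<4,\ |X|<2\delta Y\},
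\]
where $V_L=L^2V(LX,LY)$ and $\beta_L=L^\kappa\beta(LX,LY)$. Since $r$ is comparable to $y$ on $\Sigma$, these coefficients are bounded with all derivatives, and $\beta_L\ge c_1>0$, uniformly in $L$.

Let $\zeta\ge0$ be a test function in this region that equals $1$ on $\{1\le Y\le2,\ |X|\le\delta Y\}$. Testing the equation with $\zeta^j$, where $j\ge2p/(p-1)$ is an integer, we get
\[
\iint|U|^p\zeta^j\le C\iint|U|\zeta^{j-2}\le C\Big(\iint|U|^p\zeta^j\Big)^{1/p}.
\]
Hence
\begin{equation}\label{mean}
\int_L^{2L}m(y)^p\,\frac{dy}y\le C\qquad\text{for all }0<L\le y_0/4 .
\end{equation}
Also $m\in L^p_{loc}((0,y_0])$ by the assumption on $W$.

{\it Step 2. H\"older estimates.} For $s=l+\alpha$, with an integer $l\ge0$ and $0<\alpha\le1$, let $[f]_s$ be the H\"older seminorm of $f^{(l)}$ with the exponent $\alpha$. Put $\|f\|_0=\sup|f|$ and $\|f\|_s=\|f\|_0+[f]_s$. On $I$, for $0\le s\le p$, we have
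\begin{align}
\big\||U|^p\big\|_s&\le C\|U\|_0^{p-1}\|U\|_s,\label{chain}\\
\|U\|_s&\le C\|U\|_{L^p}^{1-e_s}\big(\|U\|_{L^p}+[U]_{p+1}\big)^{e_s},\qquad e_s=\frac{s+1/p}{p+1+1/p}.\label{interp}
\end{align}
In (\ref{chain}) we may assume $\|U\|_0=1$. The function $|v|^p$ has a finite norm $\|\cdot\|_p$ on $[-1,1]$, so (\ref{chain}) follows from the chain rule and the convexity of H\"older norms \cite[Appendix~A]{H}. To get (\ref{interp}), compare $U$ with its Taylor polynomials on subintervals of length $h\le\delta$. This gives $\|U\|_s\le C(h^{-s-1/p}\|U\|_{L^p}+h^{p+1-s}[U]_{p+1})$, and it remains to optimize in $h$.

Let $Z=W_z$ and $I_y=[-\delta y,\delta y]$. Since $-4Z_y=H\in L^1_{loc}$,
\begin{equation}\label{transport}
Z(z,y)=Z(z,y_0)+\frac14\int_y^{y_0}H(z,y')\,dy',\qquad z\in I_y .
\end{equation}
Note that $I_y\subset I_{y'}$ for $y<y'$.

We claim that $N(y)=[Z(\cdot,y)]_{p}$, taken over $I_y$, is locally bounded on $(0,y_0]$. Let $y$ range over a compact subset of $(0,y_0]$. By (\ref{transport}), $Z(\cdot,y)$ is bounded in $L^1(I_y)$, so $\|U^y\|_0\le C(1+m(y))$. Suppose that $\|U^y\|_s\le C(1+m(y))$ for some $s\le p$. Then $\|H(\cdot,y)\|_s$ is integrable in $y$ by (\ref{chain}), and $\|Z(\cdot,y)\|_s$ is bounded by (\ref{transport}). Hence $\|U^y\|_{s+1}\le C(1+m(y))$. After finitely many steps we reach $s=p$, which proves the claim. In particular $[W(\cdot,y)]_{p+1}<\infty$ for almost every $y$.

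Now we let $y$ tend to $0$. We have $[U^y]_{p+1}=y^{-\theta}N(y)$ and
\[
H(yX,y)=y^{\sigma-2}\big(V_y(X,1)U^y+\beta_y(X,1)|U^y|^p\big).
\]
The decisive point is that
\[
e:=(p-1)e_0+e_p=\frac{p+1}{p+1+1/p}<1 .
\]
By (\ref{chain}) and (\ref{interp}), the seminorm of $H(\cdot,y)$ over $I_y$ satisfies
\begin{align}
[H(\cdot,y)]_p&\le Cy^{\theta-1}\big(1+\|U^y\|_0^{p-1}\big)\|U^y\|_p\nonumber\\
&\le Cy^{\theta-1}(1+m)^{p-e}\big(1+m+y^{-\theta}N\big)^e\le CK(y)\big(1+N(y)\big),\label{Hest}
\end{align}
where $K(y)=y^{\theta(1-e)-1}(1+m(y))^p$. Summing (\ref{mean}) over dyadic intervals shows that $K\in L^1(0,y_0)$. By (\ref{transport}),
\[
N(y)\le N(y_0)+C\int_y^{y_0}K(1+N)\,dy',
\]
so Gronwall's inequality shows that $N$ is bounded on $(0,y_0]$. Then (\ref{Hest}) gives
\begin{equation}\label{dom}
\int_0^{y_0}[H(\cdot,y)]_p\,dy<\infty .
\end{equation}

{\it Step 3. The strength of the singularity.} Since $p$ is not an even integer, $|X|^p$ is not a polynomial on $(-1,1)$. Hence there is $g\in C_0^\infty(-1,1)$ that is orthogonal to all polynomials of degree less than $p+1$ and satisfies $\int|X|^pg(X)\,dX=1$. Define
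\[
\Lambda_hf=h^{-p}\int f(hX)g(X)\,dX .
\]
By Taylor's formula $|\Lambda_hf|\le C[f]_p$, with the seminorm taken over $[-h,h]$. Moreover, $\Lambda_hf\to0$ as $h\to0$ if $[f]_{p+1}<\infty$ near $0$.

Fix $y$ such that $[W(\cdot,y)]_{p+1}<\infty$. Then $\Lambda_h(VW)\to0$. If $W(0,y)\ne0$, then also $\Lambda_h(\beta|W|^p)\to0$. If $W(0,y)=0$, then $h^{-p}|W(hX,y)|^p\to|Z(0,y)|^p|X|^p$ uniformly for $|X|\le1$. Thus, for almost every $y$,
\[
\lim_{h\to0}\Lambda_hH(\cdot,y)=J(y):=\beta(0,y)\,|Z(0,y)|^p\,{\bf 1}_{\{W(0,y)=0\}}\ \ge0 .
\]
Apply $\Lambda_h$ to (\ref{transport}). The first term tends to zero, because $Z(\cdot,y_0)$ is smooth. By (\ref{dom}) and dominated convergence,
\[
\Lambda_hZ(\cdot,y)\to\frac14\int_0^{y_0}J(y')\,dy'\quad\text{as }h\to0,\ \text{ uniformly for }y\in[h/\delta,2h/\delta].
\]
For the same $y$, an integration by parts gives
\[
|\Lambda_hZ(\cdot,y)|=h^{-p-1}\Big|\int W(hX,y)g'(X)\,dX\Big|\le Ch^\theta m(y).
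\]
By (\ref{mean}) the average of the right side over $[h/\delta,2h/\delta]$ is $O(h^\theta)$. Therefore $J=0$ almost everywhere. \fin

It remains to find small {\it smooth} data whose solution has simple zeros along a whole segment of the cone. We shall prescribe the solution on the cone and solve toward the initial line. The next lemma shows that this can be done without losing smoothness.

Let $E(v)=e^{-1/v}$ for $v>0$ and $E(v)=0$ otherwise, and put
\[
\chi(v)=\frac{E(3-v)}{E(3-v)+E(v-2)} .
\]
Then $\chi=1$ for $v\le2$, $\chi=0$ for $v\ge3$, and $|\chi^{(j)}|\le C_{j,\alpha}\chi^{1-\alpha}$ for all $j$ and all $\alpha\in(0,1)$.

\begin{lemma}\label{L2}
Let $V$, $\beta$ be smooth on $Q=[\xi',\xi'']\times[\eta',\eta'']$. Consider a uniformly bounded family of $C^1$ solutions of
\begin{equation}\label{Wl}
4W_{\xi\eta}=VW+\lambda\beta|W|^p,\qquad0<\lambda\le1,
\end{equation}
with smooth traces $\gamma=W(\xi'',\cdot)\ge0$. Assume that, uniformly over the family,
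\begin{equation}\label{flat}
W(\xi,\eta)\ge c_1\big(\gamma(\eta)+\xi''-\xi\big),\qquad|\gamma^{(j)}|\le C_{j,\alpha}\gamma^{1-\alpha}
\end{equation}
for some $c_1>0$, all $j$ and all $\alpha\in(0,1)$.

Let $Q'\subset Q$ be a convex polygon that contains, with each of its points, the segment $\xi={\rm const}$ joining this point to the side $\eta=\eta'$. Suppose that $W\ge c_2>0$ on $Q'$ and that the restrictions of $W$ to $Q'\cap\{\eta=\eta'\}$ are bounded in every $C^j$. Then the family is bounded in $C^j(Q')$ for every $j$.
\end{lemma}

\pf We show by induction on $j$ that $|\partial_\eta^jW|\le C_{j,\alpha}W^{1-\alpha}$ in $Q\cap\{\xi<\xi''\}$ for all $\alpha\in(0,1)$. This is clear for $j=0$. Suppose it holds up to the order $j$. Since $W>0$ in this region, the chain rule gives
\[
|\partial_\eta^i(W^p)|\le CW^{p-i\alpha}\le C,\qquad i\le j,
\]
if $\alpha$ is small. We may therefore differentiate the identity
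\[
W_\eta(\xi,\eta)=\gamma'(\eta)-\frac14\int_\xi^{\xi''}(VW+\lambda\beta W^p)\,d\xi_1
\]
$j$ times under the integral sign. By (\ref{flat}),
\[
|\partial_\eta^{j+1}W|\le|\gamma^{(j+1)}|+C(\xi''-\xi)\le C_{j+1,\alpha}W^{1-\alpha}.
\]

On $Q'$ the nonlinearity is smooth. The derivatives $\partial_\xi^jW$ are bounded there by the analogous induction, in which (\ref{Wl}) is integrated in $\eta$ from $\eta'$. A mixed derivative of order $j$ is a derivative of order $j-2$ of the right side of (\ref{Wl}), so it is bounded too. \fin

\begin{lemma}\label{L3}
Let $n\ge11$, $p>1$, $\tau_*>0$, $b=4/\tau$, $\rho=(\tau/3)^4$. There are $r_*\in(0,\tau_*)$ and, for all small $\lambda>0$, radial $C^1$ solutions $\psi^\lambda$ of (\ref{conf}) in the triangle $\{\tau\ge0,\ \xi\le\tau_*,\ \eta\le-r_*\}$ with the following properties.
\begin{itemize}
\item[(a)] The functions $\psi^\lambda|_{\tau=0}$ are smooth, do not vanish at $r=\tau_*$, and tend to zero in every $C^j[r_*,\tau_*]$ as $\lambda\to0$.
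\item[(b)] On a segment of positive length of the side $\xi=\tau_*$ we have $\psi^\lambda=0$ and $\partial_\xi\psi^\lambda<0$.
\end{itemize}
\end{lemma}

\pf Let $\nu=6/(n-1)\le3/5$ and $\ell=\tau_*/(1+\nu)$. The substitution $\psi=(81\lambda\ell^{-6})^{1/(p-1)}\Psi(\tau/\ell,r/\ell)$ gives
\begin{equation}\label{Psi}
\Psi_{\tau\tau}+\frac4\tau\Psi_\tau-\Psi_{rr}-\frac{n-1}r\Psi_r=\lambda\tau^4|\Psi|^p ,
\end{equation}
and the cone becomes $\xi=1+\nu$. We need solutions of (\ref{Psi}) with the property (b) whose initial values are bounded in every $C^j$ and do not vanish at $r=1+\nu$. The function $\tau^2r^{(n-1)/2}\Psi$ satisfies an equation of the form (\ref{Wl}).

For $\lambda=0$ the equation (\ref{Psi}) has the solution
\[
\Psi_0=\frac{r^{2-n}-1}{n-2}-\frac{n-1}{2(n+5)}\Big(5(r^2-1)+n(\tau^2-\nu^2)\Big).
\]
It decreases in $\tau$ and in $r$, and $\partial_\xi\Psi_0<0$. On the cone put $f(v)=\Psi_0|_{\tau=\nu+v,\,r=1-v}$. Then $f(0)=0$ and
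\[
f'(0)=1-\frac{n-1}{n+5}(n\nu-5)=0,\qquad f''(0)=0,\qquad f'''(v)=\frac{n(n-1)}{(1-v)^{n+1}}>0 .
\]
Let $\eta_j=\nu-1+j\delta$, where $0<\delta\le\nu/100$ will be fixed below. The trace $\gamma_0(\eta)$ of $\Psi_0$ on the cone vanishes to the third order at $\eta_0$ and has the sign of $\eta-\eta_0$. In particular $\Psi_0<0$ at $\tau=0$, $r=1+\nu$. Define
\[
{\mathcal T}=\{\tau\ge0,\ \xi\le1+\nu,\ \eta\le\eta_4\},\qquad{\mathcal T}_0={\mathcal T}\cap\{\xi\le1\}.
\]
On ${\mathcal T}_0$ we have $r\le1$ and $\tau\le0.52\,\nu$. Hence $\Psi_0\ge c_0>0$ there, with $c_0$ independent of $\delta$. On ${\mathcal T}\cap\{\eta\ge\eta_1\}$ we have $\Psi_0\ge\gamma_0(\eta_1)>0$.

{\it Step 1. The background solution.} Let $\widetilde\Psi$ solve (\ref{Psi}) in $\mathcal T$ with the same initial value as $\Psi_0$. By Lemma~\ref{L4} it exists for small $\lambda$, and $\widetilde\Psi\to\Psi_0$ as $\lambda\to0$ in $C^1({\mathcal T})$ and in $C^\infty({\mathcal T}_0)$. Its even extension in $\tau$ from ${\mathcal T}_0$ is smooth.

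For $\eta_1\le\eta\le\eta_4$ the function $\widetilde\Psi$ is bounded away from zero. Integrate (\ref{Wl}) in $\xi$ starting from $\xi=1$, and differentiate repeatedly in $\eta$. It follows that the trace $\widetilde\gamma$ of $\widetilde\Psi$ on the cone is bounded in every $C^j[\eta_1,\eta_4]$. It is also bounded below by a positive constant on this interval. These bounds are uniform for small $\lambda$.

{\it Step 2. Changing the trace.} In the rectangle $Q=[1-\nu/2,1+\nu]\times[\eta_1,\eta_4]$ we have $\tau\ge\nu/4$ and $r\ge1/2$. We solve (\ref{Psi}) in $Q$ with the Goursat data
\[
\Psi=\widetilde\Psi\ \text{ on }\eta=\eta_1,\qquad
\Psi=\chi\Big(\frac{\eta-\eta_0}\delta\Big)\widetilde\gamma(\eta)\ \text{ on }\xi=1+\nu .
\]
Integrating (\ref{Wl}) in $\xi$ and $\eta$ gives a Volterra equation. For small $\lambda$ it has a unique solution $\Psi\in C^1(Q)$, and $\Psi=\widetilde\Psi$ for $\eta\le\eta_2$. As $\lambda\to0$ we have $\Psi\to\Psi_0+d$ in $C^1(Q)$. Here $d$ solves the linear equation, vanishes for $\eta\le\eta_2$, and equals $(\chi-1)\gamma_0$ on the cone.

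For $j\le3$ the $j$-th derivative of $(\chi-1)\gamma_0$ is $O(\delta^{3-j})$. The Volterra equation and its derivatives then give, with constants independent of $\delta$,
\begin{equation}\label{d}
|d|+|d_\xi|\le C\delta^3,\qquad\|d\|_{C^3(Q)}\le C .
\end{equation}
So if $\delta$ is small, and then $\lambda$ is small, we have $\Psi_\xi\le-c_1<0$ in $Q$. This proves (b), on the segment $\eta_3\le\eta\le\eta_4$. It also shows that $\tau^2r^{(n-1)/2}\Psi$ satisfies (\ref{flat}). By Lemma~\ref{L2}, $\Psi$ is bounded in $C^j(Q\cap\{\xi\le1\})$ for every $j$. By interpolation it converges to $\Psi_0+d$ in each of these norms.

{\it Step 3. Reaching $\tau=0$.} Let $r_1=1-5\nu/8$. The part of ${\mathcal T}\cap\{r\ge r_1\}$ where $\eta\ge\eta_1$ lies in $Q$, and ${\mathcal T}\cap\{r\le r_1\}\subset{\mathcal T}_0$. On ${\mathcal T}\cap\{r\ge r_1\}$ define $\Psi$ by Step 2 where $\eta\ge\eta_1$, and put $\Psi=\widetilde\Psi$ where $\eta\le\eta_2$. Its Cauchy data on the line $r=r_1$ are smooth and even in $\tau$, and they converge in $C^\infty$ to those of $\Psi_0+d$.

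We use the classical observation that $\partial_\tau^2+4\tau^{-1}\partial_\tau$ is the radial Laplacian in $\R^5$. With $\tau=|Y|$, $Y\in\R^5$, the equation (\ref{Psi}) is a wave equation in which $r$ plays the role of time:
\begin{equation}\label{side}
\Psi_{rr}+\frac{n-1}r\Psi_r-\Delta_Y\Psi=-\lambda|Y|^4F(\Psi),\qquad F(v)=|v|^p .
\end{equation}
The set ${\mathcal T}\cap\{r\le r_1\}$ becomes the cone $|Y|\le r+\eta_4$, $r\le r_1$. It is the domain of determinacy of its base, a ball of radius $3\nu/8+4\delta$.

First extend $d$ to this cone by solving (\ref{side}) with $\lambda=0$. Its data are supported in a shell of thickness $2\delta$. By (\ref{d}) their norm in $H^3\times H^2$ is $O(\delta^{1/2})$. The energy inequality and the embedding $H^3(\R^5)\subset L^\infty$ give $|d|\le C\delta^{1/2}$ in the cone. We now fix $\delta$ so small that Step 2 applies and $|d|\le c_0/4$.

Next replace $F$ by a function in $C_0^\infty(0,\infty)$ that equals $v^p$ on $[c_0/2,\ \max_{{\mathcal T}_0}\Psi_0+c_0]$. The modified equation has a smooth nonlinearity with the small factor $\lambda$. By the energy method it has a smooth solution in the whole cone. This solution is radial in $Y$, is bounded in every $C^j$, and tends uniformly to $\Psi_0+d$. For small $\lambda$ its values lie in the interval where $F$ was not changed, so it solves (\ref{Psi}).

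The two pieces have the same Cauchy data on the noncharacteristic line $r=r_1$. Hence they form a solution in $\mathcal T$ that is smooth across this line. Its initial value is bounded in every $C^j$, and it equals that of $\Psi_0$ for $r\ge r_1$. In particular it is negative at $r=1+\nu$. \fin

\noindent{\bf Completion of the proof of Theorem~\ref{T1}.} Choose $\tau_*<\min\{R/2,\tau(T)\}$. Apply a bounded extension operator to the functions $\psi^\lambda|_{\tau=0}$ of Lemma~\ref{L3}, so as to obtain smooth functions supported in a fixed compact subinterval of $(0,R)$. For small $\lambda$ this gives a radial $\varphi_1\in C_0^\infty(B)$ with $\|\varphi_1\|_{H^s}<\varepsilon$. Lemma~\ref{L4} yields (i).

Suppose that (ii) or (iii) fails. In either case there is a radial solution $\psi\in L^p_{loc}(D)$, where
\begin{equation}\label{D}
D=\{0<\tau<\tau(T),\ r>0,\ r+\tau<R\},
\end{equation}
which equals the local solution for small $\tau$. If (ii) fails, this follows from Lemma~\ref{L5}(a), applied to the strong solution, its rotations, and the local solution. By Lemma~\ref{L5}(b), $\psi=\psi^\lambda$ in the triangle of Lemma~\ref{L3}. Hence $W=0$ on a segment of the cone $z=0$, and the one-sided derivative $W_z$ does not vanish there.

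The local solution is smooth near $\tau=0$, $r=\tau_*$, because its initial value is not zero at this point. Choose $y_0<2\tau_*$ close to $2\tau_*$, and then choose $\delta$ small. The hypotheses of Lemma~\ref{L1} are then satisfied, and the segment lies in $y<y_0$. This contradicts that lemma. \fin

\noindent{\bf Proof of Corollary~\ref{C1}.} Choose disjoint balls $B_{ij}$, $i,j\ge1$, in a compact subset of $B$. Theorem~\ref{T1} with $T=1/i$ gives $\varphi_{ij}\in C_0^\infty(B_{ij})$ with $j\|\varphi_{ij}\|_{H^{i+j}}\le2^{-i-j}$. Then $\varphi=\sum j\varphi_{ij}$ belongs to $C_0^\infty(B)$, and $\varphi/j=\varphi_{ij}$ on $B_{ij}$. It remains to apply (ii). \fin

\noindent{\bf Proof of Proposition~\ref{P1}.} The solution of $U''+2t^{-1}U'=U^p$, $U(0)=1$, $U'(0)=0$ is a positive radial solution of $\Delta U=U^p$ in $\R^3$. There is no entire solution of this kind \cite{Ke}, so $U$ tends to infinity at a finite time. Hence $\delta U(\delta^{(p-1)/2}t)$ solves the equation in (\ref{S}) and blows up at $\tau=\tau_\delta=C\delta^{-(p-1)/6}$.

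Let $L=2\tau_\delta$ and $\tau(T)=2L$, and let $B$ be a flat ball of radius $5L$. Put $\varphi_1=\delta\chi_0(r/L)$, where $\chi_0\in C_0^\infty(1/2,4)$ equals $1$ on $[1,3]$. Then
\[
\|\varphi_1\|_{H^s}\le C\delta L^{n/2}=C\delta^{1-n(p-1)/12}\to0\qquad\text{as }\delta\to0 .
\]
Lemma~\ref{L4} gives (i). By Lemma~\ref{L5}, a solution violating (ii) or (iii) is continuous in the triangle with the base $[L,3L]$. It also equals the blowing up solution there for $\tau<\tau_\delta$, which is impossible. \fin

\section{Equation without singularity. Proof of Theorem~\ref{T2}}\label{S3}

Here the coefficients are smooth across $\tau=0$ and there are two free data, so the construction is shorter. Choose $\tau_*<\min\{R/2,\tau(T)\}$. For small $\delta>0$ consider (\ref{Wl}) in the square
\[
Q=[\tau_*-4\delta,\tau_*]\times[-\tau_*,-\tau_*+4\delta]
\]
with the Goursat data
\[
W(\tau_*,\eta)=\gamma(\eta):=\chi\Big(\frac{\eta+\tau_*}\delta\Big),\qquad W(\xi,-\tau_*)=1+\tau_*-\xi .
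\]
If $\delta$ is small, then for every $\lambda\in(0,1]$ successive approximations give a $C^1$ solution with $|W|\le2$ and $W_\xi=-1+O(\delta)\le-1/2$. Thus $W\ge\gamma+(\tau_*-\xi)/2$, and (\ref{flat}) holds.

The line $\tau=0$ is a diagonal of $Q$. At each point of $Q'=Q\cap\{\tau\le0\}$ either $\eta+\tau_*\le2\delta$ or $\tau_*-\xi\ge2\delta$. Hence $W\ge\delta$ on $Q'$. By Lemma~\ref{L2} the Cauchy data of $W$ on the diagonal are bounded in every $C^j$, uniformly in $\lambda$.

The function
\[
\psi^\lambda=\lambda^{1/(p-1)}e^{-\frac12\int b}\,r^{-(n-1)/2}\,W
\]
solves (\ref{conf}) in the triangle $Q\cap\{\tau\ge0\}$. Its Cauchy data are smooth and tend to zero in every $C^j$ as $\lambda\to0$, and $\psi^\lambda>0$ at $\tau=0$, $r=\tau_*$. On the segment $\xi=\tau_*$, $3\delta\le\eta+\tau_*\le4\delta$ we have $\psi^\lambda=0$ and $\partial_\xi\psi^\lambda<0$.

These are the properties (a) and (b) of Lemma~\ref{L3}. The completion of the proof of Theorem~\ref{T1} and the proof of Corollary~\ref{C1} now apply to the pair $(\varphi_0,\varphi_1)$ without change. \fin

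\section{Global in time solution. Proof of Theorem~\ref{T3}}\label{S4}

We use two known estimates. The first is due to Kateb \cite{Ka}: for real-valued $f$, $p>1$ and $0<\alpha<p+1/2$,
\begin{equation}\label{Kateb}
\big\||f|^p\big\|_{H^\alpha(\R)}\le C\|f\|_{L^\infty(\R)}^{p-1}\|f\|_{H^\alpha(\R)} .
\end{equation}
If $p$ is an even integer, this is the usual product estimate and holds for all $\alpha>0$. The second is the Strichartz estimate \cite{KT}: with $\omega=\sqrt{-\Delta}$, for $2<q_0,q<\infty$ and $\frac1{q_0}+\frac{n-1}{2q}\le\frac{n-1}4$,
\begin{equation}\label{Str}
\|e^{\pm i\tau\omega}f\|_{L^{q_0}(\R;L^q(\R^n))}\le C\|f\|_{\dot H^{n/2-n/q-1/q_0}} .
\end{equation}

Under the hypotheses of the theorem $p>7/2$. Put $s_c=n/2-2/(p-1)$. If $p>p_+(n)$, then $s_c<p+3/2$, and we choose $s_0\in(s_c,p+3/2)$. If $p$ is even, we choose any $s_0>s_c$. In both cases (\ref{Kateb}) holds with $\alpha=s_0-1$. Let
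\[
q=(n-1)(p-1),\qquad\frac1q<\varrho<\frac1q+s_0-s_c,
\]
and define
\[
\|f\|_{\mathcal Y}=\|\nabla f\|_{H^{s_0-1}},\qquad
\|f\|_{\mathcal Z}=\|\langle\omega\rangle^\varrho f\|_{L^q},\qquad
\|f\|_{\mathcal N}=\|f\|_{H^{s_0-1}}+\|f\|_{L^{2n/(n+2)}} .
\]
Here $\mathcal Y$ is understood as a subspace of $L^{2n/(n-2)}$. Let
\[
\|\psi\|_{\mathcal X}=\sup_{\tau\ge0}\langle\tau\rangle^2\|\psi(\tau)\|_{\mathcal Y}
+\sup_{j\ge0}\|\langle\tau\rangle^2\psi\|_{L^{p-1}(j,j+1;\mathcal Z)} .
\]

{\it The linear estimate.} Put $h(v)=\sin v-v\cos v$, so that $|h(v)|\le C\min\{v,v^3\}$ for $v\ge0$. The solution of $\psi_{\tau\tau}+4\tau^{-1}\psi_\tau-\Delta\psi=\tau^4F$ with the initial value $\varphi_1$ is
\begin{equation}\label{Duh}
\psi=\frac{3h(\tau\omega)}{(\tau\omega)^3}\varphi_1
+\int_0^\tau\Big[\frac{\tau_1^2}{\tau^2}\,\frac{\sin((\tau-\tau_1)\omega)}\omega
+\frac{\tau_1h((\tau-\tau_1)\omega)}{\tau^3\omega^3}\Big]\tau_1^4F(\tau_1)\,d\tau_1 .
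\end{equation}
For $0<\tau_1\le\tau$ we have
\[
\frac{\langle\tau\rangle^2|h(\tau\omega)|}{(\tau\omega)^3}\le C(1+\omega^{-2}),\qquad
\frac{\langle\tau\rangle^2\tau_1^6}{\tau^2}\le C\langle\tau_1\rangle^6,\qquad
\frac{\langle\tau\rangle^2\tau_1^5|h((\tau-\tau_1)\omega)|}{\tau^3\omega^3}\le\frac{C\langle\tau_1\rangle^6}{\omega^2}.
\]
To the term with the sine we apply the energy estimate and (\ref{Str}) with $q_0=p-1$. The Sobolev index in (\ref{Str}) is then $s_c-1/q\ge1$, and $s_c-1/q+\varrho<s_0$. For the other two terms we use the Sobolev inequalities
\[
\|f\|_{\mathcal Y}+\|f\|_{\mathcal Z}\le C\|\nabla f\|_{H^{s_0}},\qquad
\|\nabla\omega^{-2}f\|_{H^{s_0}}\le C\|f\|_{\mathcal N}.
\]
By Minkowski's inequality,
\begin{equation}\label{lin}
\|\psi\|_{\mathcal X}\le C\big(\|\varphi_1\|_{H^{s_0+1}}+\|\varphi_1\|_{L^{2n/(n+2)}}\big)+C\int_0^\infty\langle\tau\rangle^6\|F(\tau)\|_{\mathcal N}\,d\tau .
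\end{equation}
In the same way, if $\varphi_1=0$, then
\begin{equation}\label{lin0}
\sup_\tau\langle\tau\rangle^2\|\nabla\psi\|_{L^2}\le C\int_0^\infty\langle\tau\rangle^6\big(\|F\|_{L^2}+\|F\|_{L^{2n/(n+2)}}\big)\,d\tau .
\end{equation}

{\it The nonlinear estimate.} Write $x=(x_1,x')$. Apply (\ref{Kateb}) in $x_1$, and then the H\"older and Sobolev inequalities:
\[
\big\||f|^p\big\|_{L^2_{x'}H^{s_0-1}_{x_1}}
\le C\|f\|^{p-1}_{L^q_{x'}L^\infty_{x_1}}\|f\|_{L^{2(n-1)/(n-3)}_{x'}H^{s_0-1}_{x_1}}
\le C\|f\|_{\mathcal Z}^{p-1}\|f\|_{\mathcal Y}.
\]
Summing over the coordinate directions gives the same bound for $\||f|^p\|_{H^{s_0-1}}$. Further, ${\mathcal Z}\subset L^{n(p-1)}$ and ${\mathcal Y}\subset L^{n(p-1)/2}$. Hence $G=|f_1|^p-|f_2|^p$ satisfies
\[
\|G\|_{L^2}+\|G\|_{L^{2n/(n+2)}}\le C\sum_{i=1,2}\big(\|f_i\|_{\mathcal Z}+\|f_i\|_{\mathcal Y}\big)^{p-1}\|\nabla(f_1-f_2)\|_{L^2}.
\]
The series $\sum_j\langle j\rangle^{6-2p}$ converges, because $p>7/2$. Therefore
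\[
\int_0^\infty\langle\tau\rangle^6\big\||\psi|^p\big\|_{\mathcal N}\,d\tau\le C\|\psi\|_{\mathcal X}^p .
\]

Take $s=s_0+1$ and $\varepsilon$ small. By (\ref{lin}), the map defined by (\ref{Duh}) with $F=3^{-4}|\psi|^p$ preserves a small ball of $\mathcal X$. By (\ref{lin0}) it is a contraction of this ball in the metric $\sup_\tau\langle\tau\rangle^2\|\nabla(\psi_1-\psi_2)\|_{L^2}$. The ball is complete in this metric, by the weak lower semicontinuity of the norms. The fixed point is a global strong solution, since ${\mathcal Y}\subset H^1_{loc}$ and ${\mathcal Z}\subset L^{n(p-1)}$. \fin

\section{Local in time solution. Uniqueness}\label{S5}

We keep the notation of (\ref{conf}) and (\ref{W}).

\begin{lemma}\label{L4}
(a) Let the data of (\ref{R}), or of (\ref{S}) with $\varphi_0=0$, be smooth, radial, and compactly supported in $B\setminus\{0\}$. Then on a short time interval there is a radial strong solution supported in $B$, of class $C^2$ in $(\tau,x)$. It is smooth near every point of $\tau=0$ at which it does not vanish.

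(b) Let $\Psi_0$ be a smooth solution of (\ref{Psi}) with $\lambda=0$ in a triangle $\mathcal T$. For small $\lambda$ the equation (\ref{Psi}) has a solution in $\mathcal T$ with the same initial value, and it tends to $\Psi_0$ in $C^1({\mathcal T})$ as $\lambda\to0$. On any smaller triangle where $\Psi_0$ does not vanish, its even extension in $\tau$ is smooth and the convergence holds in $C^\infty$.
\end{lemma}

\pf Let $b=4/\tau$. The function $w=r^{(n-1)/2}\psi$ has to satisfy $w_{\tau\tau}+4\tau^{-1}w_\tau-w_{rr}=G$, where
\[
G=-\frac{(n-1)(n-3)}{4r^2}\,w+\rho\,r^{-\kappa}|w|^p ,
\]
and $\rho=\lambda\tau^4$ in the case (b). The Riemann function of the operator on the left is elementary, and the problem is equivalent to
\begin{align*}
w(\tau,r)={}&\frac34\int_{-1}^1(1-v^2)\,w(0,r+\tau v)\,dv\\
&+\frac{\tau^2}4\int_0^1\!\!\int_{|v|\le1-u}u(1+u^2-v^2)\,G(\tau u,r+\tau v)\,dv\,du .
\end{align*}
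This formula also makes sense for $\tau<0$, and it preserves evenness in $\tau$. The last term is a Volterra operator applied to $G$. It maps $C^j$ boundedly into $C^{j+1}$ for every $j\ge0$. For $j=0$ this is seen by taking $\tau u$ and $r+\tau v$ as the variables of integration. For larger $j$ one first differentiates under the integral sign.

Successive approximations converge uniformly if the time interval is short or if $\lambda$ is small. The limit is $C^1$, and then $C^2$ because $|w|^p$ is $C^1$. In a triangle where $w$ does not vanish the gain of one derivative can be iterated indefinitely, with bounds uniform in $\lambda$. This proves (b).

In the case (a) the support expands with speed at most one. For a short time it stays in $B\setminus\{0\}$, and we extend the solution by zero. For the problem (\ref{R}) we argue in the same way with d'Alembert's formula for (\ref{W}). \fin

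\begin{lemma}\label{L5}
Let $n\ge3$, and consider (\ref{R}), or (\ref{S}) with $\varphi_0=0$.

(a) Two strong solutions in $[t_0,T)\times B$ with the same data coincide in the cone $|x|+\tau<R$.

(b) Let $\psi\in L^p_{loc}(D)$, with $D$ as in (\ref{D}), be a radial solution that equals the solution of Lemma~\ref{L4}(a) for small $\tau$. Let $\mathcal T$ be a triangle with ${\mathcal T}\cap\{\tau>0\}\subset D$. Then $\psi$ is continuous on $\mathcal T$. On ${\mathcal T}\cap\{\tau<\tau'\}$ it coincides with every $C^1$ solution in this set that has the same data.
\end{lemma}

\pf (a) The difference $d$ of the two solutions satisfies $d_{\tau\tau}+bd_\tau-\Delta d=f$. Let $R'<R$, and restrict $\tau$ to a compact subinterval of $[0,\min\{R',\tau(T)\})$. By the H\"older and Sobolev inequalities,
\[
\|f(\tau)\|_{L^2(B_{R'-\tau})}\le M(\tau)\|d(\tau)\|_{H^1(B_{R'-\tau})},\qquad M\in L^1 .
\]
Let $\bar d$ be a mollification of $d$ in $x$. Its Cauchy data vanish. For (\ref{R}) this is clear. For (\ref{S}) the initial conditions give $\bar d\to0$, and the equation gives $\tau^4\bar d_\tau=C(x)+o(\tau^4)$. Since $\bar d$ is bounded, $C(x)=0$, and so $\bar d_\tau\to0$.

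The coefficient $b$ is either bounded or positive. Hence the energy inequality in the cone applies to $\bar d$. Removing the mollification, we get
\[
\|d(\tau)\|_{H^1(B_{R'-\tau})}\le C\int_0^\tau M(\tau_1)\|d(\tau_1)\|_{H^1(B_{R'-\tau_1})}\,d\tau_1 .
\]
By Gronwall's inequality $d=0$.

(b) For small $\tau$ both solutions are $C^1$. They coincide there by the argument of (a) in one space dimension. Now start from a small positive time. The right side of (\ref{W}) is integrable on the remaining part of $\mathcal T$, so d'Alembert's formula shows that $W$ is continuous. On bounded sets the nonlinearity is Lipschitz. The same formula and Gronwall's inequality then give the uniqueness. \fin

\end{document}
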